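# Sharp stability of isoperimetric and spectral gap inequalities through kernel representations of Stein solutions

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the optimal orders in three stability problems on spaces with positive Ricci curvature.

A set with deficit $\delta$ in the Lévy–Gromov or Bakry–Ledoux inequality lies within $C\sqrt\delta$, in measure, of a superlevel set of its guiding function. The law of this function lies within $C\delta$ of the model law in total variation. The constant depends only on the measure of the set, and not on the dimension. In finite dimension $N$, the set also lies within $C_N\delta^{1/N}$ of a metric ball. None of these exponents can be improved.

We then consider a normalized eigenfunction with eigenvalue $1+\varepsilon$ on an $\mathrm{RCD}(1,\infty)$ space. Its distance to the standard Gaussian law is, in the worst case, of exact order $\varepsilon\log\log(1/\varepsilon)$. We identify the leading constants in total variation and Wasserstein distance.

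Two steps of the proofs use a representation of the derivative of a Stein solution by a kernel of constant sign.

## 1. Introduction

An inequality is stable when near equality forces proximity to a case of equality. The standard Gaussian measure $\gamma$ on $\mathbb R^n$ shows what can be hoped for. Among sets of Gaussian measure $v$, half-spaces have the smallest perimeter. If the perimeter of $A$ exceeds this minimum by $\delta$, then
$$
\inf_{H\text{ half-space}}\gamma(A\triangle H)\le C(v)\sqrt\delta. \tag{1.1}
$$
This dimension-free bound, whose exponent is optimal, is due to Barchiesi, Brancolini and Julin [BBJ], following [CFMP, MN, El]. The optimal exponent on the round sphere is also $1/2$ [BDF].

These two spaces are the models for a much larger class.

**Assumption 1.1.** The measure $\mu$ is a probability measure with full support on a metric space $(X,d)$, and one of the following holds.

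1. $2\le N<\infty$, and $(X,d,\mu)$ is an essentially non-branching $\mathrm{CD}(1,N)$ space.
2. $N=\infty$, $X$ is a complete connected smooth Riemannian manifold, and $\mu=e^{-V}\mathrm{vol}$ with $V$ smooth and $\mathrm{Ric}+\mathrm{Hess}\,V\ge1$.

After rescaling, the first case covers every closed $N$-dimensional manifold with $\mathrm{Ric}\ge N-1$. The model density is
$$
p(x)=c_N\cos^{N-1}\Big(\frac{x}{\sqrt{N-1}}\Big),\qquad |x|<D:=\frac\pi2\sqrt{N-1}.
$$
For $N=\infty$ we take $D=\infty$ and $p(x)=\varphi(x)=c_\infty e^{-x^2/2}$. Let $P$ be the distribution function of $p$, and let $\overline P=1-P$. Define the profile $I$ by $I\circ P=p$ and $I(0)=I(1)=0$.

The perimeter $\operatorname{Per}(A)$ is the infimum of $\liminf\int\operatorname{lip}(g_n)\,d\mu$ over locally Lipschitz functions $g_n\to\mathbf 1_A$ in $L^1(\mu)$. The Lévy–Gromov and Bakry–Ledoux inequalities [Gr, BL, CM] state that $\operatorname{Per}(A)\ge I(\mu(A))$.

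Throughout, we fix $v\in(0,1)$ and define $a$ by $\overline P(a)=v$.

**Definition 1.2.** Let $A$ be a Borel set with $\mu(A)=v$. Its *deficit* is $\delta=\operatorname{Per}(A)-I(v)$. A *guiding function* of $A$ is a $1$-Lipschitz function $u$ that maximizes $\int(\mathbf 1_A-v)u\,d\mu$.

Guiding functions exist, being Kantorovich potentials. For a Gaussian half-space they are affine, and their superlevel sets replace half-spaces in general.

The spectral gap raises a parallel question. On an $\mathrm{RCD}(1,\infty)$ space, every nonzero eigenvalue of the nonnegative Laplacian is at least $1$, and a normalized eigenfunction with eigenvalue $1$ is standard Gaussian.

The next theorem collects the best stability estimates that we know of.

**Theorem 1.3.** *Let $A$ be as in Definition 1.2, with small deficit $\delta$.*

1. *If $N<\infty$, there is a ball $B$ of radius $D-a$ such that*
$$\mu(A\triangle B)\le C(N,v)\,\delta^{N/(N^2+2N-1)}.$$
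2. *If $N=\infty$, $v\ne1/2$ and $\eta<1/9$, then $A$ is within $C(v,\eta)\delta^\eta$, in measure, of a sublevel or superlevel set of its guiding function.*

*On an $\mathrm{RCD}(1,\infty)$ space, the following also holds.*

3. *The law of a normalized eigenfunction with eigenvalue $1+\varepsilon$, $0<\varepsilon<1$, is within $C\varepsilon\log(2/\varepsilon)$ of the standard Gaussian law in Wasserstein distance.*

*Proof by bibliography.* Part 1 is due to Cavalletti, Maggi and Mondino [CMM], who obtain a slightly larger exponent, still below $1/N$, on smooth manifolds. Part 2 is due to Mai and Ohta [MO1], who treat the law of the guiding function in [MO2]. Part 3 is due to Fathi, Gentil and Serres [FGS], following [CF, BF]. ∎

These works leave the optimal orders open.

**Contributions.** We find the optimal order in all three parts of Theorem 1.3.

- Theorem 3.1 gives the exponent $1/2$ in part 2, for every $v$. It holds for all $N\in[2,\infty]$ with the same constant.
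- Theorem 3.3 gives the exponent $1/N$ in part 1. By Example 3.4, the exponent $1/2$ of the sphere is false in general when $N>2$.
- Theorem 4.1 gives the order $\varepsilon\log\log(1/\varepsilon)$ in part 3, also in total variation. By Example 4.2, a linear bound is false.

Two steps of our proofs use an identity from the kernel calculus of Rapin and Swan [RS]. They write the derivative $f_h'(x)$ of a Stein solution as an integral of $h(\cdot)-h(x)$ against a kernel built from Mills ratios. The kernel has constant sign and known mass, which gives them sharp upper bounds.

For isoperimetry we read this representation as a lower bound. We take for $h$ the likelihood ratio of a one-dimensional conditional density to the model. Curvature forces $h(\cdot)-h(x)$ to have constant sign too, so nothing cancels, and the deficit controls total variation linearly. For the spectral gap we use the upper bound, applied to a second Stein equation whose test function is $f_h'$.

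Several other ingredients are borrowed.

- The reduction to one dimension is the needle decomposition of Klartag [Kl] and of Cavalletti and Mondino [CM]. Its use for stability is due to [CMM, MO1].
- Comparison with a tangent model density is standard. For $N=\infty$, a linear bound on a single needle appears in [MO2].
- Stein's method for eigenfunctions goes back to Meckes [Me], and [FGS] combine it with the sign in Bochner's inequality.
- Iterated Stein equations are used on Wiener chaos in [NP, MPS].

Two further observations let us pass from the needles to the whole space without loss. Optimal transport orients all needles in the same way, and concentration of measure aligns their centres.

**Remark 1.4.** We do not optimize the dependence on $v$. The spaces in Example 3.4 have a boundary, and we do not claim that $1/N$ is optimal among smooth closed manifolds.

### Outline of the paper

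Section 2 contains the one-dimensional estimates. Section 3 states their consequences for isoperimetry, and Section 4 treats the spectral gap. The corresponding proofs are in Appendices A, B and C.

## 2. Representations and deficits on the line

### 2.1 Notations

In Sections 2 and 3, the letter $C$ denotes a finite constant depending only on $v$, unless stated otherwise. We write $Z$ for a variable with density $p$ and set $\mathcal Ph=\mathbb E[h(Z)]$. The total variation distance $d_{\mathrm{TV}}$ is the largest difference between the probabilities of a Borel set, and $d_{\mathrm W}$ is the Wasserstein-1 distance. We identify a density with the measure it defines.

A *needle density* is a probability density $\rho$ that is continuous and positive on an open interval $J$, vanishes elsewhere, and satisfies on $J$, in the sense of distributions,
$$
\big(\rho^{1/(N-1)}\big)''+\frac{\rho^{1/(N-1)}}{N-1}\le0\quad(N<\infty),\qquad(\log\rho)''\le-1\quad(N=\infty).
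$$
Its distribution function is denoted by $F$, and we set $t(x)=\min\{F(x),1-F(x)\}$.

If $B\subset J$ is a locally finite union of intervals, $\partial B$ is the set of points of $J$ where $\mathbf 1_B$ jumps. We set $\operatorname{Per}_\rho(B)=\sum_{x\in\partial B}\rho(x)$.

The following facts keep our constants independent of $N$.

**Lemma 2.1.** *Let $N\in[2,\infty]$.*

1. *We have $(2\pi)^{-1/2}\le c_N\le1/2$, $p(x)\ge c_N\cos x$ on $[0,\pi/2]$, and $-p'(x)\ge xp(x)$ on $[0,D)$. Extended by zero, $p$ is Lipschitz on $\mathbb R$, and $p'$ has total variation at most $2$.*
2. *The profile is symmetric about $1/2$ and satisfies $I''\le-2$. Consequently $I(y)\ge y(1-y)$ and*
$$
I(y)-yI'(y)\ge y^2,\qquad I(y)+(1-y)I'(y)\ge(1-y)^2. \tag{2.1}
$$

### 2.2 The kernel and its sign

For $h\in L^1(p)$, the Stein equation and its canonical solution are
$$
f'+\frac{p'}{p}f=h-\mathcal Ph,\qquad f_h(x)=\frac1{p(x)}\int_{-D}^x(h-\mathcal Ph)\,p. \tag{2.2}
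$$
With the Mills ratios $\underline m=P/p$ and $\overline m=\overline P/p$, define
$$
K(x,y)=\overline m'(x)\mathbf 1_{\{y\le x\}}-\underline m'(x)\mathbf 1_{\{y>x\}}.
$$
This is the kernel $K^{1,0}_{p,1}$ of [RS]. The first identity below is part of their Theorem 3.1. We add a quantitative form of the sign condition.

**Proposition 2.2.** *If $h$ is bounded and continuous at $x\in(-D,D)$, then*
$$
f_h'(x)=\mathbb E\big[K(x,Z)\big(h(Z)-h(x)\big)\big]. \tag{2.3}
$$
*Moreover $\mathbb E[K(x,Z)]=-1$ and, for every $y$,*
$$
-p(x)K(x,y)\ge\min\{P(x),\overline P(x)\}^2. \tag{2.4}
$$
*In particular, $|f_h'(x)|\le\sup h-\inf h$.*

### 2.3 From the kernel to the deficit

We begin with half-lines.

**Proposition 2.3.** *Let $\rho$ be a needle density, let $x\in J$, and set $\Delta=\rho(x)-I(F(x))$. Then $\Delta\ge0$. If $\Delta\le t(x)^2/2$, there is $b\in\mathbb R$ such that*
$$
d_{\mathrm{TV}}\big(\rho,p(\cdot-b)\big)\le\frac{4\Delta}{t(x)^2}.
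$$

A general set with small deficit may be close to a left or a right half-line. Condition (2.5) below selects the right one.

**Proposition 2.4.** *Let $\rho$ be a needle density. Let $B\subset J$ be a locally finite union of intervals such that $\rho(B)=v$ and*
$$
\rho\big(B\cap(s,\infty)\big)\ge v\,\rho\big((s,\infty)\big)\qquad\text{for all }s\in\mathbb R. \tag{2.5}
$$
*Define $b$ by $\rho((a+b,\infty))=v$. Then*
$$
\rho\big(B\triangle(a+b,\infty)\big)+d_{\mathrm{TV}}\big(\rho,p(\cdot-b)\big)\le C\big(\operatorname{Per}_\rho(B)-I(v)\big).
$$

## 3. Consequences for isoperimetry

In this section Assumption 1.1 holds, and $A$ is a Borel set with measure $v$ and finite deficit $\delta$.

### 3.1 Level sets of the guiding function

A guiding function has an absolutely continuous law, by Theorem B.1 below. We may therefore add a constant to it so that $\mu(u\le0)=1/2$.

**Theorem 3.1.** *For every guiding function $u$ of $A$, normalized in this way,*
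$$
\mu\big(A\triangle\{u>a\}\big)\le C\sqrt\delta,\qquad d_{\mathrm{TV}}(u_\#\mu,p)\le C\delta. \tag{3.1}
$$
*The constant depends only on $v$. In particular, it does not depend on $N$.*

**Example 3.2 (Correlated Gaussian measure).** Both exponents in (3.1) are optimal for $N=\infty$. For $0<s\le1$, let $\mu$ be the centred Gaussian law on $\mathbb R^2$ with inverse covariance matrix
$$
\begin{pmatrix}1+s^2&-s\\-s&2\end{pmatrix}\ge\mathrm{Id}.
$$
The variable $\xi=\sqrt{1+s^2}\,x-sy/\sqrt{1+s^2}$ is standard Gaussian and independent of $y$. The set $A=\{\xi>a\}$ has deficit $\delta=I(v)(|\nabla\xi|-1)\le s^2$.

On each horizontal line, $A$ is a right half-line of conditional measure $v$. Integration by parts in $x$ therefore writes $\int(\mathbf 1_A-v)u\,d\mu$ as the integral of $\partial_xu$ against a strictly positive function. A guiding function must have $\partial_xu=1$ almost everywhere. Being $1$-Lipschitz, it equals $x$ after normalization.

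The boundary of $A$ makes an angle of order $s$ with the vertical, so $\mu(A\triangle\{x>r\})\ge c(v)s$ for every $r$. Also, $x$ has variance $2/(2+s^2)$, so its distance to $\varphi$ in total variation is of order $s^2$.

### 3.2 Metric balls

In finite dimension, the second bound in (3.1) locates a point where $u$ is almost $D$. This point serves as a centre.

**Theorem 3.3.** *Let $N<\infty$, and let $\bar x$ be a maximum point of a guiding function of $A$. Then*
$$
\mu\big(A\triangle B(\bar x,D-a)\big)\le C(N,v)\,\delta^{1/N}.
$$

**Example 3.4 (Truncated lune).** Let $N\ge2$ be real. For small $r>0$, equip
$$
X_r=\{x\in\mathbb S^2:\ x_1\ge|x_2|,\ x_1\ge r|x_3|\}
$$
with the spherical distance and with the probability measure $\mu_r$ proportional to $x_1^{N-2}\mathrm{vol}$. After multiplying distances by $\sqrt{N-1}$, this space satisfies Assumption 1.1.

Let $A$ be the intersection of $X_r$ with a cap centred at the removed tip $e_3=(0,0,1)$, chosen so that $\mu_r(A)=v$. We show in Appendix B that
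$$
\delta\le C(N,v)\,r^N,\qquad\inf_B\mu_r(A\triangle B)\ge c(N,v)\,r, \tag{3.2}
$$
where $B$ ranges over all balls of $X_r$ and their complements. The exponent $1/N$ is therefore optimal for every $N\ge2$ and every $v$.

## 4. Application to the spectral gap

Let $(X,d,\mu)$ be an $\mathrm{RCD}(1,\infty)$ probability space with Laplacian $L$. This includes the second case of Assumption 1.1. Expectations of functions on $X$ are taken under $\mu$. In this section and in Appendix C, $Z$ is standard Gaussian and all constants are absolute.

**Theorem 4.1.** *Let $-LU=(1+\varepsilon)U$, with $\mathbb E[U^2]=1$ and $0<\varepsilon\le1/20$. There is a number $\theta$ such that*
$$
0\le\theta\le\varepsilon\log\log(1/\varepsilon)+C\varepsilon \tag{4.1}
$$
*and*
$$
d_{\mathrm{TV}}\big(U,\sqrt{1+\theta}\,Z\big)+d_{\mathrm W}\big(U,\sqrt{1+\theta}\,Z\big)\le C\varepsilon. \tag{4.2}
$$
*Consequently,*
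$$
d_{\mathrm{TV}}(U,Z)=\frac\theta{\sqrt{2\pi e}}+O(\varepsilon),\qquad d_{\mathrm W}(U,Z)=\frac\theta{\sqrt{2\pi}}+O(\varepsilon). \tag{4.3}
$$

The law of $U$ is thus within $O(\varepsilon)$ of a Gaussian law, but the variance of that law may have to differ from $1$.

**Example 4.2 (Truncated Gaussian measure).** Let $\mu$ be the standard Gaussian law conditioned on $[-R,R]$, and let $U$ be the first nonconstant Neumann eigenfunction. We show in Appendix C that, as $R\to\infty$, we have $\varepsilon\to0$ and
$$
\theta=\varepsilon\log\log(1/\varepsilon)+O(\varepsilon). \tag{4.4}
$$
The worst-case distances in (4.3) are therefore $(2\pi e)^{-1/2}\varepsilon\log\log(1/\varepsilon)$ and $(2\pi)^{-1/2}\varepsilon\log\log(1/\varepsilon)$, up to $O(\varepsilon)$.

## 5. Use of generative AI

This paper was written by an AI system. No proof relies on computer calculation.

## Appendix A. Proofs from Section 2

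**Proof of Lemma 2.1.** We treat $N<\infty$; the Gaussian case is direct. Put $s=x/\sqrt{N-1}$. Then $\log(p(x)/c_N)=x^2s^{-2}\log\cos s$, and $s^{-2}\log\cos s$ decreases from $-1/2$ on $(0,\pi/2)$. Hence
$$
\cos x\,\mathbf 1_{\{|x|<\pi/2\}}\le p(x)/c_N\le e^{-x^2/2}.
$$
Integration gives the bounds on $c_N$.

On $[0,D)$ we have $-p'/p=\sqrt{N-1}\tan s\ge x$. The function $|p'|=c_N\sqrt{N-1}\cos^{N-2}s\,\sin s$ is unimodal there, with supremum at most $c_N$. The total variation of $p'$ is therefore at most $4c_N\le2$.

Finally, $I'(P)=p'/p$ and $I''(P)=-1/(p\cos^2s)\le-2$. The function $I(y)-y(1-y)$ is concave and vanishes at $0$ and $1$, so it is nonnegative. Taylor's formula at $y$, evaluated at $0$ and $1$, gives (2.1). ∎

**Proof of Proposition 2.2.** Rearranging (2.2) gives
$$
f_h(x)=\overline m(x)\int_{-D}^xhp-\underline m(x)\int_x^Dhp.
$$
Since $(\overline m+\underline m)p=1$, differentiation yields $f_h'(x)=\mathbb E[K(x,Z)h(Z)]+h(x)$. The choice $h=1$ shows that $\mathbb E[K(x,Z)]=-1$, and (2.3) follows. Moreover,
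$$
p\,\underline m'=I(P)-PI'(P),\qquad-p\,\overline m'=I(P)+\overline P\,I'(P).
$$
Thus (2.4) follows from (2.1). ∎

**Proof of Proposition 2.3.** We first find $b$ and $c$ such that
$$
\rho\le c\,p(\cdot-b),\qquad\text{with equality at }x. \tag{A.1}
$$
For $N=\infty$, take a supporting line at $x$ of the concave function $\log\rho(y)+y^2/2$.

For $N<\infty$, let $r=\rho^{1/(N-1)}$. Choose a positive multiple $k$ of $\cos((\cdot-b)/\sqrt{N-1})$, with $|x-b|<D$, that has the same value and right derivative as $r$ at $x$. On $J\cap(b-D,b+D)$, the function $r'k-rk'$ is nonincreasing and vanishes at $x$. Hence $r/k$ is maximal at $x$, and $r\le k$ on this interval. Since $r$ is positive on $J$, we must have $J\subset(b-D,b+D)$. This proves (A.1).

Translate so that $b=0$, and let $\ell=\rho/p$. Then $0\le\ell\le c=\ell(x)$ and $\mathcal P\ell=1$. In particular $c\ge1$ and
$$
d_{\mathrm{TV}}(\rho,p)=\mathbb E[(\ell(Z)-1)_+]\le c-1.
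$$
The Stein solution for the test function $\ell$ is $f_\ell=(F-P)/p$. Evaluating all functions at $x$, equation (2.2) and the concavity of $I$ give
$$
pf_\ell'=\rho-I(P)-I'(P)(F-P)\le\rho-I(F)=\Delta.
$$
On the other hand, both factors in (2.3) are nonpositive for $h=\ell$. By (2.4),
$$
\Delta\ge\min\{P,\overline P\}^2\,\mathbb E[c-\ell(Z)]=\min\{P,\overline P\}^2(c-1)\ge0. \tag{A.2}
$$

It remains to locate $P=P(x)$. Suppose that $P\le F$. By (A.1), $F\le cP$ and $\rho=cI(P)$. By (2.1), the derivative of $I(y)/y$ is at most $-1$. Therefore
$$
\rho\ge F\,\frac{I(P)}P\ge I(F)+F(F-P).
$$
The case $P\ge F$ is symmetric, and in both cases $|P-F|\le\Delta/t(x)$. If $\Delta\le t(x)^2/2$, then $\min\{P,\overline P\}\ge t(x)/2$, and (A.2) completes the proof. ∎

**Proof of Proposition 2.4.** Write $\delta=\operatorname{Per}_\rho(B)-I(v)$ and $\omega=\min\{v,1-v\}$. The set $\partial B$ is nonempty and locally finite in $J$, and $t$ tends to zero at the ends of $J$. Let $x_1$ maximize $t$ on $\partial B$, and put $t_1=t(x_1)$. Let $t_2$ be the maximum of $t$ on $\partial B\setminus\{x_1\}$, or zero if this set is empty. Proposition 2.3 gives
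$$
I(t_1)+I(t_2)\le I(\omega)+\delta.
$$

Consider a component of $J\setminus\partial B$ whose closure contains the median of $\rho$. Its complement has measure at most $t_1+t_2$ and, up to a null set, contains $B$ or $J\setminus B$. Hence $t_1+t_2\ge\omega$, and so $t_1\ge\omega/2$.

If $t_1\ge\omega$, then $\delta\ge I(t_2)\ge t_2/2$. If $t_1<\omega$, concavity gives
$$
I(\omega)\le I(t_1)+I'(t_1)t_2,\qquad I(t_2)\ge t_2I(t_1)/t_1,
$$
so that $\delta\ge t_1t_2$ by (2.1). In both cases
$$
0\le t_2\le2\delta/\omega. \tag{A.3}
$$
The left-hand side of the claimed inequality is at most $2$. We may therefore assume that $\delta$ is smaller than a constant depending on $v$.

The only point of $\partial B$ in the interval $\{t>t_2\}$ is $x_1$. Thus $B$ differs from $(x_1,\infty)$ or from $(-\infty,x_1)$ by a set of measure at most $2t_2$. In the second case,
$$
\rho\big(B\cap(x_1,\infty)\big)\le2t_2<v\omega/2\le v\,\rho\big((x_1,\infty)\big),
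$$
which contradicts (2.5). The first case therefore holds. It gives
$$
|1-F(x_1)-v|\le2t_2,\qquad\rho\big(B\triangle(a+b,\infty)\big)\le4t_2\le C\delta.
$$

By (2.1) and $I\le1/2$, we have $|I'|\le1/\omega$ on $[\omega/2,1-\omega/2]$. Since $\rho(x_1)\le I(v)+\delta$, it follows that $\rho(x_1)-I(F(x_1))\le C\delta$. Proposition 2.3 now gives $b'$ with $d_{\mathrm{TV}}(\rho,p(\cdot-b'))\le C\delta$.

Testing on $(a+b,\infty)$ yields $|\overline P(a+b-b')-\overline P(a)|\le C\delta$. As $p=I(P)\ge\omega/4$ wherever $P\in[\omega/2,1-\omega/2]$, we obtain $|b-b'|\le C\delta$. Finally,
$$
d_{\mathrm{TV}}\big(p(\cdot-b),p(\cdot-b')\big)\le p(0)|b-b'|\le C\delta.\qquad∎
$$

## Appendix B. Proofs from Section 3

We use the localization theorem in the following form. See [Kl] for $N=\infty$ and [CM] for $N<\infty$.

**Theorem B.1.** *Let $u$ be a guiding function of $A$. There is a set $\mathcal T$ of full measure on which $|u(x)-u(y)|=d(x,y)$ defines an equivalence relation. Denote its classes by $(X_q)_{q\in Q}$. There is a disintegration $\mu=\int\mu_q\,\mathfrak q(dq)$, with $\mathfrak q$ a probability measure, such that for almost every $q$:*

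1. *$\mu_q$ is a probability measure on $X_q$, and $\mu_q(A)=v$;*
2. *$u$ maps $X_q$ isometrically onto an interval, and $u_\#\mu_q$ has a needle density $\rho_q$.*

The general statement allows an exceptional set on which $\mathbf 1_A-v$ vanishes almost everywhere. Here this set is null.

We also use the integrated form of the isoperimetric inequality [BL, CM]: if $\mu(E)\ge1/2$, then
$$
\mu\big(d(\cdot,E)\le r\big)\ge P(r)\qquad\text{for }r\ge0. \tag{B.1}
$$

**Proof of Theorem 3.1.** Put $\nu=u_\#\mu$ and $B_q=u(A\cap X_q)$.

*Step 1: orientation of the needles.* Let $\pi$ be an optimal coupling, for the cost $d$, of the positive and negative parts of $(\mathbf 1_A-v)\mu$. By Kantorovich duality, $u(x)-u(y)=d(x,y)$ for $\pi$-almost every $(x,y)$. Both marginals are absolutely continuous with respect to $\mu$. For almost every pair, $x$ and $y$ therefore lie in the same class $X_q$, and $u(x)\ge u(y)$.

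Let $S$ be the intersection of $\{u>s\}$ with a measurable union of classes. Then $y\in S$ implies $x\in S$, and so
$$
\int_S(\mathbf 1_A-v)\,d\mu=\pi(x\in S)-\pi(y\in S)\ge0.
$$
The union of classes is arbitrary. Taking rational $s$ and using continuity, we find that $(\rho_q,B_q)$ satisfies (2.5) for almost every $q$.

*Step 2: the deficit on the needles.* Choose locally Lipschitz functions $g_n$ with
$$
\sum_n\|g_n-\mathbf 1_A\|_{L^1(\mu)}<\infty,\qquad\int\operatorname{lip}(g_n)\,d\mu\to\operatorname{Per}(A).
$$
Then $g_n\to\mathbf 1_A$ in $L^1(\mu_q)$ for almost every $q$. Set
$$
\delta_q=\liminf_n\int\operatorname{lip}(g_n)\,d\mu_q-I(v).
$$
Fatou's lemma gives $\int\delta_q\,d\mathfrak q\le\delta$.

Along $X_q$, the derivative of $g_n$ is bounded by $\operatorname{lip}(g_n)$. We apply the lower semicontinuity of the total variation with the continuous positive weight $\rho_q$. For almost every $q$, it shows that $B_q$ is a locally finite union of intervals up to a null set, and that $\operatorname{Per}_{\rho_q}(B_q)\le I(v)+\delta_q$.

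Define $b_q$ by $\mu_q(u>a+b_q)=v$. This quantile is measurable in $q$. Proposition 2.4 gives
$$
\mu_q\big(A\triangle\{u>a+b_q\}\big)+d_{\mathrm{TV}}\big(\rho_q,p(\cdot-b_q)\big)\le C\delta_q. \tag{B.2}
$$
In particular,
$$
d_{\mathrm{TV}}\Big(\nu,\int p(\cdot-b_q)\,\mathfrak q(dq)\Big)\le C\delta. \tag{B.3}
$$

*Step 3: alignment of the needles.* Let $\psi(b)=\int_{-1}^1p(x-b)\,dx$. Apply (B.1) to $\{u\le0\}$ and to $\{u\ge0\}$. Since $u$ is $1$-Lipschitz, this gives $\nu([-1,1])\ge\psi(0)$. By (B.3),
$$
\int\big(\psi(0)-\psi(b_q)\big)\,\mathfrak q(dq)\le C\delta.
$$
The function $\psi$ is even, and it is nonincreasing on $[0,\infty)$. For $0\le b\le1/2$, Lemma 2.1 gives
$$
-\psi'(b)=p(1-b)-p(1+b)\ge p(1-b)-p(1)\ge\frac{b\,p(1)}2\ge\frac b{10}.
$$
Hence $\psi(0)-\psi(b)\ge\min\{b^2,1\}/80$ for all $b$, and
$$
\int\min\{b_q^2,1\}\,\mathfrak q(dq)\le C\delta. \tag{B.4}
$$

*Step 4: conclusion.* By (B.2) and $p\le1/2$,
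$$
\mu_q\big(A\triangle\{u>a\}\big)\le C\delta_q+\min\{|b_q|,1\}.
$$
Integrate in $q$ and use (B.4) with the Cauchy–Schwarz inequality. We obtain the bound $C(\delta+\sqrt\delta)$. This proves the first inequality in (3.1), which is trivial for $\delta\ge1$.

For the second, Lemma 2.1 gives $\|p(\cdot-b)-p+bp'\|_{L^1}\le b^2$. Set $\bar b=\int b_q\mathbf 1_{\{|b_q|\le1\}}\,d\mathfrak q$. From (B.3) and (B.4),
$$
\|\nu-p+\bar b\,p'\|_{L^1}\le C\delta.
$$
Both $\nu$ and $p$ give mass $1/2$ to $(-\infty,0]$. Integrating over this half-line shows that $|\bar b|\,p(0)\le C\delta$. Since $\|p'\|_{L^1}=2p(0)$, we conclude that $d_{\mathrm{TV}}(\nu,p)\le C\delta$. ∎

**Proof of Theorem 3.3.** Constants may now depend on $N$, and we may assume $\delta\le1$. The space is compact, and the Bishop–Gromov inequality [St] gives
$$
\mu\big(B(x,r)\big)\ge\overline P(D-r)\qquad\text{for all }x\in X,\ r>0.
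$$
Normalize $u$ as in Theorem 3.1. The set $\{u>u(\bar x)\}$ is empty, so $\overline P(u(\bar x))\le C\delta$ by (3.1). Since $\overline P(x)\ge c(D-x)^N$ on $[-D,D]$, we have $u(\bar x)\ge D-\eta$ with $\eta=C\delta^{1/N}$.

The ball $B=B(\bar x,D-a)$ is therefore contained in $E=\{u>a-\eta\}$. Both $B$ and $\{u>a\}$ are subsets of $E$, and
$$
\mu(B)\ge v,\qquad\mu(u>a)\ge v-C\delta,\qquad\mu(E)\le v+\eta/2+C\delta.
$$
Hence $\mu(B\triangle\{u>a\})\le\eta+C\delta$. The claim follows from (3.1), because $\sqrt\delta\le\delta^{1/N}$ for $N\ge2$. ∎

**Details for Example 3.4.** Constants may depend on $N$ and $v$. We work with the unscaled spherical distance, for which the model density is proportional to $\sin^{N-1}$ on $(0,\pi)$. Rescaling changes the deficit by a factor depending only on $N$.

The set $X_r$ is geodesically convex and lies in the open hemisphere $\{x_1>0\}$. On this hemisphere $\mathrm{Hess}\,x_1=-x_1\,\mathrm{Id}$, so the $N$-Ricci tensor of the weight $x_1^{N-2}$ equals $N-1$. Thus $X_r$ is a non-branching $\mathrm{CD}(N-1,N)$ space.

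Let $\tau$ be the distance to $e_3$, and let $\alpha\in[-\pi/4,\pi/4]$ be the longitude. On the full lune $X_0$, the measure $\mu_0$ is proportional to $\sin^{N-1}\tau\,\cos^{N-2}\alpha\,d\tau\,d\alpha$. Every cap $\{\tau<s\}$ of $X_0$ therefore has zero deficit.

The set $X_0\setminus X_r$ lies within distance $Cr$ of $\pm e_3$ and has measure $O(r^N)$. It follows that $A=X_r\cap\{\tau<\tau_r\}$ with $\tau_r=\tau_0+O(r^N)$, and that $\delta=O(r^N)$.

For the lower bound, we claim that for small $r$, every cap $B(z,R)$ of $\mathbb S^2$ satisfies
$$
\mu_0\big(\{\tau<\tau_r\}\triangle B(z,R)\big)\ge c\,d(z,e_3). \tag{B.5}
$$
Otherwise there is a sequence with $r\to0$ along which the ratio of the left-hand side to $d(z,e_3)$ tends to zero. Any limiting cap agrees with $\{\tau<\tau_0\}$ inside the lune. Its boundary circle contains an arc of $\{\tau=\tau_0\}$, so the two caps coincide. Hence $s:=d(z,e_3)\to0$ and $R\to\tau_0$.

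Writing $\alpha_z$ for the longitude of $z$, the boundary of $B(z,R)$ is then the graph
$$
\tau=R+s\cos(\alpha-\alpha_z)+O(s^2).
$$
The integral $\int_{-\pi/4}^{\pi/4}|\beta+\cos(\alpha-\alpha_z)|\,d\alpha$ is bounded below by a positive constant, uniformly in $\beta\in\mathbb R$ and $\alpha_z$. The left-hand side of (B.5) is therefore at least $cs-O(s^2)$, a contradiction.

Every point of $X_r$ is at distance at least $\arctan r$ from both $e_3$ and $-e_3$. Up to null sets, balls of $X_r$ and their complements are thus traces of caps with $d(z,e_3)\ge\arctan r$. Replacing $\mu_0$ by $\mu_r$ in (B.5) costs $O(r^N)=o(r)$. This proves (3.2). ∎

## Appendix C. Proofs from Section 4

Let $T_t=e^{tL}$ and $\Gamma(g)=|\nabla g|^2$. We use the following standard facts on $\mathrm{RCD}(1,\infty)$ spaces [AGS, BGL]:
$$
\Gamma(T_tg)\le e^{-2t}T_t\Gamma(g),\qquad(e^{2t}-1)\Gamma(T_tg)\le T_t(g^2), \tag{C.1}
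$$
$$
\operatorname{Var}(T_tg)\le e^{-2t}\operatorname{Var}(g),\qquad\|T_tg\|_{1+e^{2t}}\le\|g\|_2. \tag{C.2}
$$

Set $\lambda=1+\varepsilon$ and $G=\Gamma(U)/\lambda$, so that $\mathbb E[G]=1$. Since $T_tU=e^{-\lambda t}U$, these facts give, for $r\ge2$,
$$
\|U\|_r\le r^{\lambda/2},\qquad\|G\|_r\le C\|U\|_{2r}^2,\qquad T_tG\ge e^{-2\varepsilon t}G. \tag{C.3}
$$

Call $\psi\in C^2(\mathbb R)$ *admissible* if $\psi$, $\psi'$ and $\psi''$ grow at most polynomially. By (C.3) and the chain rule, $\psi(U)$ then belongs to the domain of $L$, and
$$
\lambda^{-1}L\psi(U)=\psi''(U)-U\psi'(U)+\psi''(U)(G-1). \tag{C.4}
$$
For admissible $\psi$, define
$$
\sigma(\psi)=\mathbb E\big[G\big(L\psi(U)+2\varepsilon\psi(U)\big)\big].
$$
Finally, let $\Lambda(x)=\frac12\log(1+x^2)$.

**Lemma C.1.** *The linear functional $\sigma$ is nonnegative on nonnegative functions. Moreover,*
$$
\sigma(1)=2\varepsilon,\qquad\operatorname{Var}(G)\le4\varepsilon,\qquad\lambda^{-1}\sigma(\Lambda)\le\varepsilon\log\log(1/\varepsilon)+C\varepsilon.
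$$

*Proof.* If $\psi\ge0$, the symmetry of $T_t$ and (C.3) give $\mathbb E[G\,T_t\psi(U)]\ge e^{-2\varepsilon t}\mathbb E[G\psi(U)]$. Differentiating at $t=0$ proves that $\sigma(\psi)\ge0$. The value of $\sigma(1)$ is immediate.

Next, (C.2) and (C.3) give
$$
e^{-2\varepsilon}\big(1+\operatorname{Var}G\big)\le\mathbb E[G\,T_1G]=1+\operatorname{Var}(T_{1/2}G)\le1+e^{-1}\operatorname{Var}G.
$$
Since $\varepsilon\le1/20$, this implies $\operatorname{Var}G\le4\varepsilon$.

For an integer $n\ge2$, (C.4), (C.3) and the Cauchy–Schwarz inequality yield
$$
\sigma(x^{2n})\le4\lambda n^2\,\mathbb E\big[G^2U^{2n-2}\big]\le Cn^2(4n)^{\lambda n}.
$$
For every $M\ge1$, we have $\Lambda(x)\le\Lambda(M)+(x/M)^{2n}$. Choose $n=\lceil\log(1/\varepsilon)\rceil$ and $M^2=e^2(4n)^\lambda$. By positivity,
$$
\sigma(\Lambda)\le\varepsilon\log(1+M^2)+Cn^2e^{-2n}\le\lambda\varepsilon\log n+C\varepsilon.\qquad∎
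$$

We now take $p=\varphi$ in (2.2). Let $h$ be smooth with bounded derivatives, and suppose that $0\le h\le1$ or that $h$ is $1$-Lipschitz. The classical Stein factors [CGS, Lemma 2.4] give $|f_h|\le2$ and $|f_h'|\le2$. Set
$$
k=f_h',\qquad g(x)=\int_0^xf_k(y)\,dy.
$$
Thus $g''-xg'=k-\mathcal Pk$.

**Lemma C.2.** *The function $g$ is admissible, and*
$$
|g''|\le4,\qquad|g-(\mathcal Pk)\Lambda|\le C,\qquad\mathcal Pk=-\tfrac12\mathbb E\big[(Z^2-1)h(Z)\big].
$$

*Proof.* Proposition 2.2, applied to $k$, gives $|g''|=|f_k'|\le4$. In particular $g$ is admissible.

For $x\ge0$, integration by parts in the formula $f_k(x)=-\varphi(x)^{-1}\int_x^\infty(f_h'-\mathcal Pk)\varphi$ gives
$$
f_k(x)=(\mathcal Pk)\,\overline m(x)+f_h(x)-\frac1{\varphi(x)}\int_x^\infty yf_h(y)\varphi(y)\,dy.
$$
Put $E(y)=\int_0^yds/\varphi(s)$. By Fubini's theorem,
$$
g(x)=(\mathcal Pk)\int_0^x\overline m+\int_0^xf_h(y)\big(1-y\varphi(y)E(y)\big)\,dy-E(x)\int_x^\infty yf_h(y)\varphi(y)\,dy.
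$$
As $y\to\infty$, both $\overline m(y)$ and $\varphi(y)E(y)$ equal $y^{-1}+O(y^{-3})$. The first integral is therefore $\Lambda(x)+O(1)$, and the second is bounded. The last term is at most $2\varphi(x)E(x)\le C$ in absolute value. The case $x\le0$ is symmetric.

Finally, the Stein equation and Gaussian integration by parts give
$$
\mathbb E\big[(Z^2-1)h(Z)\big]=\mathbb E\big[(Z^2-1)(f_h'(Z)-Zf_h(Z))\big]=-2\,\mathbb E[Zf_h(Z)]=-2\,\mathcal Pk.\qquad∎
$$

**Proof of Theorem 4.1.** Set $\theta=\sigma(\Lambda)/\lambda$. Lemma C.1 gives (4.1).

Apply (C.4) to a primitive of $f_h$ and take expectations. This yields
$$
\mathbb E[h(U)]-\mathcal Ph=-\mathbb E\big[k(U)(G-1)\big].
$$
Now apply (C.4) to $g$, multiply by $G-1$, and take expectations. Since $G-1$ and $Lg(U)$ are centred,
$$
\lambda^{-1}\big(\sigma(g)-2\varepsilon\,\mathbb E[Gg(U)]\big)=\mathbb E\big[k(U)(G-1)\big]+\mathbb E\big[g''(U)(G-1)^2\big].
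$$
By Lemmas C.1 and C.2, the last term is at most $16\varepsilon$ in absolute value, and $\mathbb E[Gg(U)]=O(1)$. The positivity of $\sigma$ also gives
$$
|\sigma(g)-(\mathcal Pk)\sigma(\Lambda)|\le C\sigma(1)=2C\varepsilon.
$$
Combining these estimates, we obtain, uniformly in $h$,
$$
\mathbb E[h(U)]-\mathcal Ph=\frac\theta2\,\mathbb E\big[(Z^2-1)h(Z)\big]+O(\varepsilon). \tag{C.5}
$$

Taylor's formula in $\theta$ shows that the density of $\sqrt{1+\theta}\,Z$ equals $\varphi(x)\big(1+\frac\theta2(x^2-1)\big)$, up to an error $O(\theta^2)$ in $L^1((1+|x|)\,dx)$. Since $\theta^2=O(\varepsilon)$, (C.5) gives
$$
\mathbb E[h(U)]-\mathbb E\big[h(\sqrt{1+\theta}\,Z)\big]=O(\varepsilon).
$$
Smooth test functions suffice to compute both distances, so (4.2) follows.

The same expansion gives $d_{\mathrm{TV}}(\sqrt{1+\theta}\,Z,Z)=\theta\varphi(1)+O(\theta^2)$. Also, $d_{\mathrm W}(\sqrt{1+\theta}\,Z,Z)=(\sqrt{1+\theta}-1)\sqrt{2/\pi}$. Together with (4.2), these prove (4.3). ∎

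**Details for Example 4.2.** The space is $\mathrm{RCD}(1,\infty)$, and $L=\partial^2-x\partial$ with Neumann conditions. Let $w>0$ be the first Dirichlet eigenfunction of $-\partial^2+x\partial$ on $(-R,R)$, with eigenvalue $\varepsilon$. It is even. Its odd primitive $U$ is increasing and satisfies $-LU=(1+\varepsilon)U$ with Neumann conditions. We normalize so that $\mathbb E[U^2]=1$, that is, $\mathbb E[w^2]=\lambda$.

From $(\varphi w')'=-\varepsilon\varphi w$ we see that $w$ decreases on $[0,R]$, and that
$$
0\le-w'(x)\le\varepsilon w(0)/\varphi(x),\qquad0\le x\le R. \tag{C.6}
$$
Integrating over $[0,R]$ gives $\varepsilon\ge\varphi(R)/R$. The Rayleigh quotient of $\min\{1,R-|x|\}$ gives $\varepsilon\le C\varphi(R-1)$. Hence $\varepsilon\to0$ and
$$
\log\log(1/\varepsilon)=2\log R+O(1).
$$
For large $R$, (C.6) also gives $w\ge w(0)/2$ on $[0,R/2]$. The normalization then implies $1\le w(0)\le C$. Therefore $|U(x)|\ge R/4$ whenever $|x|\ge R/2$.

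Here $G=w^2/\lambda$. The derivatives of $G$ and of $\psi(U)$ vanish at $\pm R$, so two integrations by parts give
$$
\sigma(\psi)=\mathbb E\big[\psi(U)(LG+2\varepsilon G)\big]=\frac2\lambda\,\mathbb E\big[\psi(U)\,w'^2\big].
$$
The measure $(2/\lambda)w'^2\mu$ has total mass $\sigma(1)=2\varepsilon$. By (C.6), its mass on $[-R/2,R/2]$ is at most
$$
C\varepsilon^2R/\varphi(R/2)=O(\varepsilon/\log R).
$$
Outside this interval, $\Lambda(U)\ge\log(R/4)$. Thus $\sigma(\Lambda)\ge2\varepsilon\log R-C\varepsilon$. Since $\varepsilon\log R\to0$, we obtain
$$
\theta=\sigma(\Lambda)/\lambda\ge\varepsilon\log\log(1/\varepsilon)-C\varepsilon.
$$
Together with (4.1), this proves (4.4). ∎
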